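\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theor]{Definition}
\newtheorem{rmk}[theor]{Remark}
\newtheorem{question}[theor]{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Crit}{Crit}

\begin{document}

\title{Large entropy and algebraicity of local conjugacies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a holomorphic conjugacy between two degree $d$ endomorphisms of $\PP^k$, defined only near the support of an ergodic measure of entropy greater than $(k-1)\log d$, is a branch of an invariant algebraic correspondence. We assume that one of the maps is not postcritically finite and that neither has a totally invariant subvariety of codimension at least two. The entropy bound is optimal in every dimension. This extends to all dimensions the local-to-global principle for conjugacies of rational maps due to Inou and to Ji and Xie.
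\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and motivation}

A rational map of the Riemann sphere is almost determined by a small piece of its dynamics. Following work of Buff and Epstein \cite{BE}, Inou \cite{Inou} proved that two rational maps with holomorphically conjugate polynomial-like restrictions are factors of a common rational map. Ji and Xie \cite{JX} extended this principle to conformal repellers of nonexceptional maps. It is closely tied to the algebraicity of local symmetries of the measure of maximal entropy, for which see \cite{Levin, DFG, JX} and, more recently, \cite{BH}.

These results concern dimension one. In higher dimension there are rigidity theorems for maps that share their whole equilibrium measure, for example \cite{Zhang}. To our knowledge the following question has remained open for every $k\ge2$.

\begin{question}\label{q:main}
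Let $f$ and $g$ be endomorphisms of $\PP^k=\PP^k(\C)$ that are holomorphically conjugate near a compact invariant set. How large must this set be to force the conjugacy to be algebraic?
\end{question}

Some condition is needed, since two fixed points with the same generic multipliers are always locally conjugate. We answer Question \ref{q:main} in terms of entropy for all maps outside two explicit special classes. The invariant set may be a Cantor set of equilibrium measure zero. The conjugacy is not assumed to respect the Julia sets, the equilibrium measures, or the Green currents.

\subsection{The main theorem}

All endomorphisms are holomorphic and have algebraic degree at least $2$. Recall that $f$ is \emph{postcritically finite} if every irreducible component of its critical hypersurface $\Crit(f)$ has a finite forward orbit.

\begin{defi}
An endomorphism $f$ of $\PP^k$ is \emph{admissible} if every nonempty proper algebraic subset $E$ with $f^{-1}(E)=E$ has pure codimension one.
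\end{defi}

Every rational map of $\PP^1$ is admissible. For $k\ge2$, the admissible maps that are not postcritically finite contain a dense Zariski open subset of the space of endomorphisms of each degree, by \cite{DS09} and \cite{GTV}.

\begin{theor}\label{thm:main}
Let $f$ and $g$ be admissible endomorphisms of $\PP^k$ of degrees $d\ge d'$, and suppose that $f$ is not postcritically finite. Let $\nu$ be an ergodic $f$-invariant probability measure with
\[
h_\nu(f)>(k-1)\log d .
\]
Let $W$ be an open neighborhood of $\supp\nu$ all of whose components meet $\supp\nu$. Let $\sigma:W\to\PP^k$ be holomorphic and generically of rank $k$ on each component, and assume that
\[
\sigma\circ f=g\circ\sigma\quad\text{near }\supp\nu .
\]
Then $d=d'$, and the Zariski closure $Z\subset\PP^k\times\PP^k$ of the graph of $\sigma$ has pure dimension $k$ and satisfies $(f\times g)(Z)=Z$.
\end{theor}

\subsection{Repellers and polynomial-like restrictions}

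The following consequence is the counterpart of Inou's theorem. See \cite[Sec.~2]{DS10} for polynomial-like maps in several variables.

\begin{cor}\label{cor:inou}
Let $f$ and $g$ be admissible endomorphisms of $\PP^k$ of degrees $d$ and $d'$, neither of them postcritically finite. Suppose that either
\begin{enumerate}
\item a biholomorphism conjugates $f$ to $g$ near a compact set $\Lambda\supset f(\Lambda)$ with $h_{\mathrm{top}}(f|_\Lambda)>(k-1)\log\max(d,d')$, or
\item $f$ and $g$ have biholomorphically conjugate polynomial-like restrictions of topological degree greater than $\max(d,d')^{k-1}$.
\end{enumerate}
Then $d=d'$. Moreover there are an integer $m\ge1$, an endomorphism $F$ of an irreducible projective variety $Y$, and generically finite surjective morphisms $\pi_1,\pi_2:Y\to\PP^k$ such that $\pi_1\circ F=f^m\circ\pi_1$ and $\pi_2\circ F=g^m\circ\pi_2$.
\end{cor}

\subsection{Optimality}

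The strict inequality in Theorem \ref{thm:main} cannot be relaxed.

\begin{prop}\label{prop:sharp}
For all $k\ge1$ and $d\ge2$ there are $f=g$, $\nu$, and a transcendental local biholomorphism $\sigma$ that satisfy all the hypotheses of Theorem \ref{thm:main}, except that $h_\nu(f)=(k-1)\log d$.
\end{prop}

The hypothesis on critical orbits cannot simply be dropped either, as Remark \ref{rmk:lattes} shows. We do not determine which postcritically finite or nonadmissible maps satisfy the conclusion.

\subsection{Outline of the paper}

Section \ref{sec:background} recalls the facts we use and extracts from $\nu$ a system of more than $d^{k-1}$ contracting inverse branches, after passing to an iterate. The main new step is in Section \ref{sec:critical}. A fixed hypersurface contains only $O(d^{(k-1)n})$ of the $n$-th preimages of a general point of its image, so some composition of our branches avoids the critical set. From this we deduce that $\sigma$ carries all iterated preimages of a wandering critical hypersurface of $f$ into critical hypersurfaces of iterates of $g$. In Section \ref{sec:isolation} we show that a map matching so many hypersurfaces cannot be deformed. The main results are proved in Section \ref{sec:proofs}, and the examples are in Section \ref{sec:examples}.

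Several ingredients are adapted from earlier work. The selection of inverse branches by area is due to Lyubich \cite{Lyubich} and Briend--Duval \cite{BD2}, and the use of bounded lifts to prove normality to Ueda \cite{Ueda}. Rescaling near-identity symmetries at a repelling point goes back to Levin \cite{Levin}. The use of Siu's theorem to pass from finiteness to algebraicity follows Dujardin--Favre--Gauthier \cite{DFG}.

\section{Dynamics background and contracting branches}\label{sec:background}

Let $f$ be an endomorphism of $\PP^k$ of degree $d$, and let $\omega$ be the Fubini--Study form. Our general reference is \cite[Sec.~1]{DS10}. The forms $d^{-n}(f^n)^*\omega$ converge to the Green current $T_f$, with uniform convergence of local potentials, and $f^*T_f=d\cdot T_f$. The pullback of $T_f$ to $\C^{k+1}\setminus\{0\}$ is $dd^cG_f$, where $G_f-\log\|\cdot\|$ descends to a continuous function on $\PP^k$.

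The equilibrium measure $\mu_f=T_f^k$ is mixing and gives no mass to proper local analytic sets. We write $J_f$ for its support. The repelling periodic points that belong to $J_f$ are dense in $J_f$.

An \emph{inverse branch} of $f^n$ on a connected open set $U$ is a holomorphic map $\varphi:U\to\PP^k$ with $f^n\circ\varphi=\id$. Then $f^n$ has no critical point in $\varphi(U)$, and
\[
\varphi^*T_f=d^{-n}T_f,\qquad \varphi^*\mu_f=d^{-kn}\mu_f .
\]
Distinct inverse branches of $f^n$ on $U$ have disjoint images. A \emph{ball} is a Euclidean ball in an affine chart.

\begin{theor}[{\cite{BD2}, \cite[Sec.~1.4]{DS10}}]\label{thm:branches}
Let $\varepsilon>0$. Every point outside a proper algebraic subset, depending on $\varepsilon$, is the center of a ball on which $f^n$ has at least $(1-\varepsilon)d^{kn}$ inverse branches for each $n$, with images whose diameters tend uniformly to $0$ as $n\to\infty$.
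\end{theor}

\begin{theor}[{Special case of \cite[Thm.~1.1]{DS08}}]\label{thm:equi}
If $f$ is admissible, there is a possibly empty hypersurface $\cE_f$ with $f^{-1}(\cE_f)=\cE_f$ such that
\[
d^{-n}(f^n)^*[H]\longrightarrow \deg(H)\,T_f
\]
for every irreducible hypersurface $H\not\subset\cE_f$.
\end{theor}

This conclusion passes to iterates, and it is our only use of admissibility.

\begin{theor}[{\cite{Dinh}, \cite{dT}, \cite[Thm.~C]{Du2}}]\label{thm:large}
An ergodic measure $\nu$ with $h_\nu(f)>(k-1)\log d$ is supported in $J_f$, and all its Lyapunov exponents are positive.
\end{theor}

Let $(\hat f,\hat\nu)$ be the natural extension of $(f,\nu)$. Positivity of the exponents has the following standard consequence \cite{BD1,Du1}. For $\hat\nu$-almost every backward orbit $\hat x=(x_{-n})_{n\ge0}$ there are $r,C>0$ and $\theta<1$ such that, for all $n$, the inverse branch of $f^n$ sending $x_0$ to $x_{-n}$ is defined and $C\theta^n$-Lipschitz on the $r$-neighborhood of $x_0$.

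\begin{lem}\label{lem:ifs}
In the setting of Theorem \ref{thm:main}, there are a ball $B\subset W$ centered in $\supp\nu$, integers $m\ge1$ and $q>d^{(k-1)m}$, and distinct inverse branches $\varphi_1,\dots,\varphi_q$ of $f^m$ on $B$ such that
\[
\varphi_i(B)\Subset B\qquad\text{and}\qquad g^m\circ\sigma\circ\varphi_i=\sigma\ \text{ on }B .
\]
\end{lem}

\begin{proof}
Fix $h$ with $(k-1)\log d<h<h_\nu(f)$. By the Brin--Katok formula \cite{BK}, there are $\delta>0$, $n_0$, and a set $A$ of backward orbits in $\supp\nu$ with $\hat\nu(A)>0$ such that the Bowen balls satisfy
\[
\nu(B_n(x_0,\delta))\le e^{-hn}\qquad(\hat x\in A,\ n\ge n_0).
\]
We take $\delta$ so small that $\sigma\circ f=g\circ\sigma$ on the $\delta$-neighborhood of $\supp\nu$. Shrinking $A$, we may assume that $r,C,\theta$ are uniform on $A$. Decreasing $r$, we may assume that all the corresponding inverse branches have images of diameter less than $\delta$. Shrinking $A$ once more, we may assume that all the points $x_0$ lie in $\frac12B$, for a ball $B$ of diameter less than $r$ centered in $\supp\nu$.

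For infinitely many $m$, the set $A\cap\hat f^m(A)$ has measure at least $\hat\nu(A)^2/2$. Each $\hat x$ in this set determines an inverse branch $\varphi$ of $f^m$ on $B$ with
\[
\varphi(x_0)=x_{-m}\in\tfrac12B,\qquad \varphi(B)\subset B_m(x_{-m},\delta).
\]
For large $m$ it follows that $\varphi(B)\Subset B$, that $g^m\circ\sigma\circ\varphi=\sigma$, and that $\nu(\varphi(B))\le e^{-hm}$. The images of these branches contain all the points $x_{-m}$, so their union has measure at least $\hat\nu(A)^2/2$. There are therefore at least $e^{hm}\hat\nu(A)^2/2$ of them, which exceeds $d^{(k-1)m}$ for large $m$.
\end{proof}

Replacing $f$ and $g$ by their $m$-th iterates, we assume in Sections \ref{sec:critical} and \ref{sec:isolation} that $\varphi_1,\dots,\varphi_q$ are distinct inverse branches of $f$ on a ball $B$ that meets $J_f$, with
\begin{equation}\label{eq:ifs}
q>d^{k-1},\qquad \varphi_i(B)\Subset B,\qquad g\circ\sigma\circ\varphi_i=\sigma .
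\end{equation}
The new map $f$ is still not postcritically finite. For a word $w=i_n\cdots i_1$ we put $\varphi_w=\varphi_{i_n}\circ\dots\circ\varphi_{i_1}$. These are $q^n$ distinct inverse branches of $f^n$, and $g^n\circ\sigma\circ\varphi_w=\sigma$.

\section{Analytic continuation and critical hypersurfaces}\label{sec:critical}

\subsection{Continuation off the postcritical set}

Let $P=\bigcup_{n\ge1}f^n(\Crit f)$. This is a countable union of hypersurfaces, possibly dense in $\PP^k$, and $f(P)\subset P$. By an \emph{arc} we mean a nonconstant holomorphic map $\iota$ from a connected neighborhood of $[0,1]$ in $\C$ into an algebraic curve of $\PP^k$. Continuation along $\iota$ means analytic continuation of germs in $k$ variables along the path $\iota|_{[0,1]}$.

\begin{lem}\label{lem:continue}
If $\iota$ is an arc with $\iota(0)\in B$ and $\iota([0,1])\cap P=\emptyset$, then $\sigma$ continues holomorphically along $\iota$.
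\end{lem}

\begin{proof}
Since $\iota([0,1])$ avoids the critical values of all iterates, each $\varphi_w$ continues along $\iota$. Let $\iota_w$ be the resulting lift of $\iota$. It suffices to find one word $w$, say of length $n$, with $\iota_w([0,1])\subset B$. Then $g^n\circ\sigma\circ\varphi_w$ provides the continuation.

Let $\Gamma$ be the irreducible curve containing the image of $\iota$. Fix a relatively compact neighborhood $\Delta_0$ of $[0,1]$ in the domain of $\iota$, and let $s$ bound the cardinality of the fibers of $\iota|_{\Delta_0}$. Let $\ell$ be a large integer, to be chosen below. Take a convex neighborhood $\Delta\subset\Delta_0$ of $[0,1]$ whose image avoids the critical values of $f^\ell$.

Call a word $w$ of length $n$ \emph{good} if $\iota_w$ extends holomorphically to $\Delta$ and $\iota_w(\Delta)$ avoids $\Crit(f^n)$. All words of length $\ell$ are good. By uniqueness of lifts, distinct good words $w,w'$ of length $n$ satisfy $\iota_w(t)\ne\iota_{w'}(t)$ for all $t\in\Delta$. Thus each point of $\PP^k$ equals $\iota_w(t)$ for at most $s$ pairs $(w,t)$ with $w$ good of length $n$.

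The sets $\iota_w(\Delta)$ lie in the curve $f^{-n}(\Gamma)$, whose degree is at most $d^{(k-1)n}\deg\Gamma$. Every component of this curve maps onto $\Gamma\not\subset P$, so none is contained in $f(\Crit f)$. By B\'ezout's theorem, $\iota_w(\Delta)$ meets $f(\Crit f)$ for at most $c_0d^{(k-1)n}$ good words of length $n$, where $c_0$ is independent of $n$ and $\ell$. For every other good word $w$, all $q$ words $iw$ are good, because $\Delta$ is simply connected. The proportion of good words of any length is therefore at least
\[
1-c_0\sum_{n\ge\ell}\big(d^{k-1}/q\big)^n .
\]
We choose $\ell$ so that this is at least $1/2$.

The areas $\int_\Delta\iota_w^*\omega$, for $w$ good of length $n$, add up to at most $s\,d^{(k-1)n}\deg\Gamma$. Hence there are good words $w_n$ of length $n$ whose areas are $O((d^{k-1}/q)^n)$ and so tend to $0$. By the area--diameter inequality of \cite{BD2}, the diameter of $\iota_{w_n}([0,1])$ tends to $0$. The points $\iota_{w_n}(0)$ lie in $\bigcup_i\varphi_i(B)\Subset B$, so $\iota_{w_n}([0,1])\subset B$ for large $n$.
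\end{proof}

\subsection{Wandering critical hypersurfaces are shared}

Choose a component $D$ of $\Crit(f)$ with infinite forward orbit. An irreducible hypersurface $H$ has \emph{level} $i\in\Z$ if $f^n(H)=f^{n+i}(D)$ for large $n$. The level is unique when it exists, and in that case every component of $f^{-1}(H)$ has level $i-1$.

Replace $D$ by a critical component of smallest level. Then all critical components that have a level have it in some interval $[0,b]$. This has two consequences. First, the divisors $(f^j)^*D$ are reduced. Second, no hypersurface of level $0$ is contained in $P$.

\begin{prop}\label{prop:critical}
There is an integer $N\ge1$ such that, for all $j\ge0$,
\[
B\cap f^{-j}(D)\subset\Crit(g^{j+N}\circ\sigma).
\]
\end{prop}

\begin{proof}
Let $N>b$. For $0\le i\le N$, the components of $f^{-(N-i)}(f^N(D))$ have level $i$. Distinct irreducible hypersurfaces meet in codimension two and $f$ is finite. So there is a countable union of proper subvarieties of $f^N(D)$ such that, for $y\in f^N(D)$ outside it, every $z\in f^{-N}(y)$ has the following properties:
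\begin{enumerate}
\item $z\notin P$;
\item if $0\le i<N$ and $f^i(z)$ belongs to a critical component $H$, then $H$ has level $i$, and in particular $i\le b$.
\end{enumerate}
Enlarging the excluded set, we may also assume the following for each critical component $H$ of level $i$: the number of points of $H\cap f^{-(N-i)}(y)$ is at most the degree of $f^{N-i}|_H$, which is at most $d^{(k-1)N}\deg H$. We call such $y$ \emph{very general}.

We count the critical points of $f^N$ in $f^{-N}(y)$, weighted by local degree. By (2), each of them is mapped by some $f^i$ to a point $z'\in H\cap f^{-(N-i)}(y)$, with $H$ critical of level $i\le b$. Again by (2), the local degree of $f^{N-i}$ at $z'$ is at most $d^{k(b+1-i)}$. So the local degrees of $f^N$ at the points of $f^{-i}(z')$ add up to at most $d^{k(b+1)}$. The weighted count is therefore at most
\begin{equation}\label{eq:count}
\deg(\Crit f)\; d^{k(b+1)}\,d^{(k-1)N}.
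\end{equation}
Since $q>d^{k-1}$, we can fix $N$ so that \eqref{eq:count} is smaller than $q^N$.

Now let $j\ge0$ and put $n=j+N$. By density, it suffices to treat points $x\in B\cap f^{-j}(D)$ for which $y=f^n(x)$ is very general. Choose $x_0\in\varphi_1^n(B)$, different from $x$, so that
\[
\gamma(t)=x_0+t(x-x_0)
\]
avoids $f^{-n}(P)$ for $0\le t<1$. Almost every $x_0$ will do, since a real cone over a countable union of complex hypersurfaces has measure zero. Then $\iota=f^n\circ\gamma$ is an arc from a point of $B$ to $y$, and $\iota([0,1))$ avoids $P$.

The $q^N$ branches $\varphi_w$ with $w$ of length $N$ continue along $\iota|_{[0,1)}$. The lifts $\iota_w(t)$ are pairwise distinct for each $t<1$. As $t\to1$ each lift converges to a point of the finite set $f^{-N}(y)$, and the number converging to $z$ is at most the local degree of $f^N$ at $z$. By the choice of $N$, some lift $\iota_w$ converges to a point $z$ at which $f^N$ is not critical.

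For this word, $\varphi_w$ continues along all of $\iota$, and $\iota_w$ is an arc starting in $B$. It avoids $P$ for $t<1$ because $f^N(P)\subset P$, and for $t=1$ by (1). By Lemma \ref{lem:continue}, $\sigma$ continues along $\iota_w$. Hence $\sigma=g^N\circ\sigma\circ\varphi_w$ continues along $\iota$ to a holomorphic germ $\tilde\sigma$ at $y$.

Near $x_0$ we have $g^n\circ\sigma=\sigma\circ f^n$. Continuing this identity along the segment $\gamma([0,1])\subset B$ gives
\[
g^n\circ\sigma=\tilde\sigma\circ f^n\quad\text{near }x .
\]
Since $f^j(x)\in D$ and $n>j$, the map $f^n$ is critical at $x$. Therefore so is $g^n\circ\sigma$.
\end{proof}

As $\mu_f$ does not charge $\Crit(\sigma)$, there is a ball $B_0\subset B$ that meets $J_f$ and on which $\sigma$ is injective. Put $V=\sigma(B_0)$ and let $\psi:V\to B_0$ be the inverse map. Proposition \ref{prop:critical} gives
\begin{equation}\label{eq:shared}
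\psi^{-1}(f^{-j}(D))\subset\Crit(g^{j+N})\qquad(j\ge0).
\end{equation}

\begin{cor}\label{cor:green}
We have $d=d'$, and $\psi^*T_f\le cT_g$ on $V$ for some $c>0$. In particular $(\psi^*T_f)^k=\rho\,\mu_g$ on $V$ for some nonzero $\rho\in L^\infty(V,\mu_g)$.
\end{cor}

\begin{proof}
The divisor $\psi^*(f^j)^*D$ is reduced, so \eqref{eq:shared} yields
\[
d^{-j}\psi^*(f^j)^*[D]\le d^{-j}\sum_{i=0}^{j+N-1}(g^i)^*[\Crit g]\quad\text{on }V .
\]
The components of $\cE_f$ are periodic, so $D\not\subset\cE_f$. By Theorem \ref{thm:equi}, the left side tends to $\deg(D)\,\psi^*T_f$, which is nonzero. The right side has mass $O((d'/d)^j)$. Hence $d'\ge d$, and so $d'=d$.

By Theorem \ref{thm:equi} for $g$, the right side converges on $V\setminus\cE_g$ to a multiple of $T_g$. This gives $\psi^*T_f\le cT_g$ off $\cE_g$. The inequality then holds on all of $V$, because a current with continuous potentials has no mass on a hypersurface. Finally, $cT_g-\psi^*T_f$ is positive and closed with continuous potentials, so $(\psi^*T_f)^k\le c^k\mu_g$. The measure on the left has mass $\mu_f(B_0)>0$.
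\end{proof}

\section{From shared hypersurfaces to isolation}\label{sec:isolation}

From now on $d=d'$. Fix $a>0$ such that $\{\rho\ge a\}$ has positive $\mu_g$-measure.

\begin{defi}
For an open set $U\subset\PP^k$, let $\cA(U)$ be the set of holomorphic maps $\kappa:U\to\PP^k$ such that
\begin{itemize}
\item[(a)] $\kappa^*T_f\le cT_g$, and
\item[(b)] $\kappa^{-1}(f^{-j}(D))\subset\Crit(g^{j+N})$ for all $j\ge0$.
\end{itemize}
Let $\cR(U)\subset\cA(U)$ consist of the maps that also satisfy
\begin{itemize}
\item[(c)] $(\kappa^*T_f)^k\ge a\mu_g$.
\end{itemize}
\end{defi}

We have shown that $\psi\in\cA(V)$.

\begin{lem}\label{lem:renorm}
Let $\varphi:U'\to U$ be an inverse branch of $g^n$. Then $\kappa\mapsto f^n\circ\kappa\circ\varphi$ maps $\cA(U)$ into $\cA(U')$ and $\cR(U)$ into $\cR(U')$.
\end{lem}

\begin{proof}
Conditions (a) and (c) are preserved because $(f^n)^*T_f=d^nT_f$ and $\varphi^*T_g=d^{-n}T_g$. For (b), suppose that $f^n(\kappa(\varphi(y)))\in f^{-j}(D)$. Then $g^{n+j+N}$ is critical at $\varphi(y)$. Since $g^n$ is not critical there, $g^{j+N}$ is critical at $y$.
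\end{proof}

\begin{lem}\label{lem:normal}
Let $U$ be connected and meet $J_g$. Every sequence in $\cA(U)$ has a locally uniformly convergent subsequence, along which the measures $(\kappa^*T_f)^k$ converge to that of the limit. If the limit satisfies \textup{(c)}, then it is generically of rank $k$ and belongs to $\cR(U)$. In particular $\cR(U)$ is compact.
\end{lem}

\begin{proof}
Normality is local, so we work on a ball where $cT_g=dd^cu$ with $u$ continuous. By (a), the currents $\kappa^*T_f$ have locally bounded mass, uniformly in $\kappa$. On a smaller ball they therefore have potentials $v_\kappa$ that are bounded in $L^1$. Both $v_\kappa$ and $u-v_\kappa$ are plurisubharmonic. By the submean inequality, the $v_\kappa$ are uniformly bounded on a still smaller ball.

Lift $\kappa$ to a holomorphic map $\tilde\kappa$ into $\C^{k+1}\setminus\{0\}$. The function $G_f\circ\tilde\kappa-v_\kappa$ is pluriharmonic, and we make it vanish by multiplying $\tilde\kappa$ by a nowhere vanishing holomorphic function. Then $\|\tilde\kappa\|$ is bounded above and below, and Montel's theorem gives normality.

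Along a convergent sequence the potentials converge locally uniformly, so the currents $\kappa^*T_f$ and their $k$-th powers converge. Thus (a) passes to the limit. If the limit $\kappa$ has rank less than $k$ everywhere, then
\[
(\kappa^*T_f)^k=\lim_n d^{-kn}(f^n\circ\kappa)^*\omega^k=0,
\]
so (c) fails. If instead $\kappa$ is generically of rank $k$, then (b) passes to the limit by Hurwitz's theorem.
\end{proof}

\begin{prop}\label{prop:isolated}
Let $U$ be connected and meet $J_g$. If $\kappa_i\in\cA(U)$ converge to $\kappa\in\cR(U)$, then $\kappa_i=\kappa$ for all large $i$.
\end{prop}

\begin{proof}
Suppose that $\kappa_i\ne\kappa$ for all $i$ in a subsequence. We first construct a nonzero vector field and then show that it contradicts (c).

Choose a repelling periodic point $p\in J_g\cap U$ at which $\kappa$ is a local biholomorphism. Let $n$ be a large multiple of its period, and let $\varphi$ be the inverse branch of $g^n$ that fixes $p$. We can choose $n$ and small balls $B_1\Subset B_2\Subset B_3\Subset U$ centered at $p$ with the following properties: $\kappa$ and $\varphi$ are defined and injective near $\overline{B_3}$, the map $\varphi$ is $1$-Lipschitz on $B_3$, and $\varphi(B_3)\subset B_1$.

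For a holomorphic map $\tau:B_2\to B_3$, put
\[
|\tau|_1=\sup_{B_1}|\tau-\id|,\qquad |\tau|_2=\sup_{B_2}|\tau-\id| .
\]
Let $\cT$ be the set of such maps $\tau\neq\id$ for which there exists $\lambda\in\cR(B_3)$ with $\lambda\circ\tau\in\cA(B_2)$. The maps $\kappa^{-1}\circ\kappa_i$ show that $|\tau|_2$ takes arbitrarily small values on $\cT$.

If $\tau\in\cT$ and $|\tau|_1$ is small enough, then $\tau(\varphi(B_2))\subset\varphi(B_3)$. The map $\tau'=g^n\circ\tau\circ\varphi$ then sends $B_2$ to $B_3$ and satisfies
\begin{equation}\label{eq:rescale}
\varphi\circ\tau'=\tau\circ\varphi,\qquad|\tau'|_2\le L|\tau|_1,
\end{equation}
where $L$ is independent of $\tau$. It belongs to $\cT$. Indeed, by Lemma \ref{lem:renorm} the map $\lambda'=f^n\circ\lambda\circ\varphi$ is in $\cR(B_3)$, and $\lambda'\circ\tau'=f^n\circ(\lambda\circ\tau)\circ\varphi$ is in $\cA(B_2)$.

We claim that there is a sequence $\tau_i\in\cT$ with $|\tau_i|_2\to0$ and $|\tau_i|_2/|\tau_i|_1$ bounded. Otherwise $|\tau|_1=o(|\tau|_2)$ as $|\tau|_2\to0$ in $\cT$. Start from $\tau\in\cT$ with $|\tau|_2$ small and apply the operation $\tau\mapsto\tau'$ repeatedly. By \eqref{eq:rescale} we obtain maps $\tau^{(r)}\in\cT$, for all $r\ge0$, such that $|\tau^{(r)}|_2$ decays faster than any geometric sequence. Since $\tau\circ\varphi^r=\varphi^r\circ\tau^{(r)}$, we have
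\[
|\tau-\id|\le|\tau^{(r)}|_2\quad\text{on }\varphi^r(B_2).
\]
For $r\ge1$ the set $\varphi^r(B_2)$ contains the ball of radius $\beta^r$ about $p$, for some fixed $\beta>0$. So $\tau-\id$ vanishes to infinite order at $p$. This contradicts $\tau\ne\id$ and proves the claim.

Take such a sequence $\tau_i$, with associated maps $\lambda_i\in\cR(B_3)$. After passing to a subsequence,
\[
\frac{\tau_i-\id}{|\tau_i|_1}\longrightarrow\zeta\quad\text{on }B_2,\qquad\lambda_i\longrightarrow\lambda\in\cR(B_3),
\]
locally uniformly. The holomorphic vector field $\zeta$ is nonzero, since its supremum on $B_1$ is $1$. As $\mu_g$ does not charge proper analytic sets, there is a point of $J_g\cap B_2$ at which $\zeta\neq0$ and $\lambda$ is a local biholomorphism. Choose a coordinate polydisc $Q\Subset B_2$ around this point on which $\lambda$ is injective and $\zeta=\partial/\partial z_1$.

We show that each hypersurface $Z_j=Q\cap\lambda^{-1}(f^{-j}(D))$ is tangent to $\zeta$. By (b), $Z_j$ is contained in the reduced hypersurface $H=\Crit(g^{j+N})$. Let $y\in Z_j$ be a smooth point of $H$; such points are dense in $Z_j$. Let $u$ be a reduced equation of $H$ near $y$. Since $\lambda_i\circ\tau_i\to\lambda$ and $\lambda$ is invertible near $y$, there are points $y_i\to y$ with
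\[
\lambda_i(\tau_i(y_i))=\lambda(y)\in f^{-j}(D).
\]
Condition (b) for $\lambda_i\circ\tau_i$ gives $y_i\in H$, and condition (b) for $\lambda_i$ gives $\tau_i(y_i)\in H$. Therefore
\[
0=\frac{u(\tau_i(y_i))-u(y_i)}{|\tau_i|_1}\longrightarrow du_y(\zeta(y)),
\]
which proves the tangency.

It follows that the currents $d^{-j}\lambda^*(f^j)^*[D]$ on $Q$ are pulled back under the projection to $(z_2,\dots,z_k)$. By Theorem \ref{thm:equi} they converge to $\deg(D)\,\lambda^*T_f$, which is thus also a pullback. So $\lambda^*T_f$ has a continuous potential independent of $z_1$, and $(\lambda^*T_f)^k=0$ on $Q$. Since $\mu_g(Q)>0$, this contradicts (c).
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:inou}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Corollary \ref{cor:green} gives $d=d'$. We keep the normalization \eqref{eq:ifs} during the first two steps, which show that $\sigma|_B$ is algebraic.

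\smallskip
\emph{Step 1. A positive proportion of the inverse branches of $g^n$ rescale $\psi$ to the same map.}
Choose a compact set $K\subset\{\rho\ge a\}\subset V$ with $\mu_g(K)=3\varepsilon>0$. Apply Theorem \ref{thm:branches} to $g$ and $\varepsilon$. We obtain a ball $U$ centered in $J_g$ and, for each $n$, a family of inverse branches of $g^n$ on $U$. Their images are disjoint and each has measure $d^{-kn}\mu_g(U)$. They cover $g^{-n}(U)$ up to a set of measure at most $\varepsilon\mu_g(U)$.

By mixing, $\mu_g(K\cap g^{-n}(U))\to3\varepsilon\mu_g(U)$. So for large $n$ at least $\varepsilon d^{kn}$ of these images meet $K$. Their diameters tend to $0$, so those that meet $K$ lie in neighborhoods $K_n\subset V$ that shrink to $K$. In particular $\eta_n=\mu_g(K_n\setminus K)\to0$. By Markov's inequality, there is a set $\cP_n$ of at least $\varepsilon d^{kn}/2$ branches $\varphi:U\to K_n$ with
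\[
\mu_g(U\setminus\varphi^{-1}(K))\le2\eta_n/\varepsilon .
\]

For $\varphi\in\cP_n$, the map $\kappa_\varphi=f^n\circ\psi\circ\varphi$ belongs to $\cA(U)$ by Lemma \ref{lem:renorm}, and
\[
(\kappa_\varphi^*T_f)^k=(\rho\circ\varphi)\,\mu_g\ge a\,\mathbf 1_{\varphi^{-1}(K)}\,\mu_g .
\]
By Lemma \ref{lem:normal}, every sequence of such maps with $n\to\infty$ has a subsequence that converges to an element of $\cR(U)$. By Proposition \ref{prop:isolated}, that subsequence is eventually constant. Since each $\cP_n$ is finite, there are only finitely many distinct maps $\kappa_\varphi$ in all. Consequently there are one map $\kappa$ and a number $\varepsilon'>0$ such that, for infinitely many $n$,
\begin{equation}\label{eq:many}
\#\{\varphi\in\cP_n:\kappa_\varphi=\kappa\}\ge\varepsilon'd^{kn}.
\end{equation}

\smallskip
\emph{Step 2. The map $\sigma|_B$ is algebraic.}
Let $\chi\ge0$ be a smooth function with compact support in $V$ that equals $1$ near $K$. Put
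\[
\Phi_n=(f^n\circ\psi,\,g^n):V\to\PP^k\times\PP^k,\qquad
\langle R_n,\theta\rangle=d^{-kn}\int_V\chi\,\Phi_n^*\theta .
\]
Each $R_n$ is a positive current of bidimension $(k,k)$. Let $\Omega$ be the sum of the two Fubini--Study forms on $\PP^k\times\PP^k$. The forms $d^{-n}\Phi_n^*\Omega$ have locally uniformly bounded potentials. By the Chern--Levine--Nirenberg inequality, their powers have locally uniformly bounded mass. Hence the $R_n$ have bounded mass. For a test form $\theta$ of degree $2k-1$, the Cauchy--Schwarz inequality gives
\[
|\langle R_n,d\theta\rangle|\le C_\theta\, d^{-kn}
\Big(\int i\,\partial\chi\wedge\bar\partial\chi\wedge\Phi_n^*\Omega^{k-1}\Big)^{1/2}
\Big(\int_{\supp\chi}\Phi_n^*\Omega^{k}\Big)^{1/2}=O(d^{-n/2}).
\]
So a limit $R$ along a subsequence satisfying \eqref{eq:many} is a positive closed current.

If $\kappa_\varphi=\kappa$, then $\Phi_n$ maps $\varphi(U)$ biholomorphically onto
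\[
\Gamma_\kappa=\{(\kappa(y),y):y\in U\}.
\]
Thus $R\ge\varepsilon'[\Gamma_\kappa]$ on $\PP^k\times U$. By Siu's theorem \cite{Siu}, the set where the Lelong number of $R$ is at least $\varepsilon'$ is analytic of dimension at most $k$. It is algebraic by Chow's theorem, and it contains $\Gamma_\kappa$. Its preimage under a suitable iterate of the finite map $f\times g$ is algebraic of dimension $k$ and contains an open piece of the graph of $\sigma|_B$. Since $B$ is connected, it contains the whole graph of $\sigma|_B$.

\smallskip
\emph{Step 3. Conclusion.}
We return to the original maps $f$ and $g$. The set $W$ has finitely many components, because they all meet the compact set $\supp\nu$. Each component $W'$ has positive $\nu$-measure, and so does $B$. By ergodicity, some $x\in W'\cap\supp\nu$ has an iterate $f^n(x)\in B$. The finite map $(f\times g)^n$ sends the graph of $\sigma$ near $x$ into the graph of $\sigma|_B$. Hence the graph of $\sigma|_{W'}$ also has a Zariski closure of dimension $k$, and $Z$ has pure dimension $k$.

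Finally, $f\times g$ maps the germ of the graph over $x\in\supp\nu$ onto its germ over $f(x)$. Since $f(\supp\nu)=\supp\nu$, we get $(f\times g)(Z)=Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inou}]
The entropy of a polynomial-like map on its filled Julia set is the logarithm of its topological degree \cite[Sec.~2]{DS10}, so (2) is a special case of (1). In case (1), after inverting the conjugacy if necessary, we may assume that $d\ge d'$. The variational principle gives an ergodic measure on $\Lambda$ to which Theorem \ref{thm:main} applies. The map $f\times g$ permutes the components of the resulting set $Z$, and each component dominates both factors. Take for $Y$ one of these components, for $m$ its period, and for $F$ the restriction of $(f\times g)^m$ to $Y$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $h$ be a rational map of degree $d$ with no exceptional point and with a fixed point $p$ whose multiplier has modulus in $(0,1)$. Some critical point $c_0$ in the basin of $p$ has infinite orbit. Identify $\PP^k$ with the space of effective divisors of degree $k$ on $\PP^1$, and let $f=g$ be the endomorphism of degree $d$ induced by $h$.

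The hyperplane of divisors containing $c_0$ is critical and has infinite orbit, so $f$ is not postcritically finite. The cardinality of $h^{-n}(x)$ tends to infinity for every $x$. Hence all backward orbits of $f$ are Zariski dense, and $f$ is admissible. The image $\nu$ of $\mu_h^{\otimes(k-1)}\otimes\delta_p$ in $\PP^k$ is ergodic and has entropy $(k-1)\log d$.

For $t\in\C^*$, let $s_t$ be multiplication by $t$ in a Koenigs coordinate at $p$. A divisor close to $\supp\nu$ consists of $k-1$ points near $J_h$ and one point near $p$. Applying $s_t$ to the latter point defines a local biholomorphism $\sigma_t$ near $\supp\nu$ that commutes with $f$.

If $\sigma_t$ is algebraic, then the graph of $s_t$ lies in an irreducible curve of $\PP^1\times\PP^1$ invariant under $h\times h$. Each curve arises for finitely many $t$. So if every $\sigma_t$ were algebraic, there would be infinitely many invariant curves of one bidegree. Forward invariance is a Zariski closed condition on curves of a given bidegree, so forward invariant curves would cover $\PP^1\times\PP^1$. This is impossible, because $\mu_h\otimes\mu_h$-almost every orbit is Zariski dense.
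\end{proof}

\begin{rmk}\label{rmk:lattes}
Theorem \ref{thm:main} fails for some postcritically finite maps. Let $f$ be the Latt\`es map of degree $16$ induced by multiplication by $4$ on $\C/(\Z+\tau\Z)$. The circle $\tau/3+\mathbb{R}/\Z$ is invariant, has entropy $\log4$, and embeds in the quotient $\PP^1$. Near its image, the transcendental function $\exp(2\pi i(z-\tau/3))$ conjugates $f$ to $g(w)=w^4$, which has a different degree.
\end{rmk}

\end{document}
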